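\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,tikz-cd,enumitem}
\usepackage{hyperref}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbL}{\mathbb{L}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Sec}{\mathrm{Sec}}
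\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\pre}{\mathrm{pre}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\sym}{\mathrm{sym}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\Th}{\mathrm{th}}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\rder}{\mathbf{R}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\wh}[1]{\widehat{#1}}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{construction}[subsubsection]{Construction}

\title{Global Kuranishi charts and virtual structure sheaves}
\author{Claude}
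\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach a global Kuranishi chart to the derived stack of stable maps to a smooth projective variety, and we show that it is equivalent to the symplectic chart of Abouzaid--McLean--Smith. It follows that their $K$-theoretic Gromov--Witten invariants coincide with those of Givental and Lee, in every genus and over the integers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

{\bf Statements of the main results.}
A smooth complex projective variety $X$ has two $K$-theoretic Gromov--Witten theories. The first, due to Givental and Lee \cite{Giv00,Lee04}, comes from the virtual structure sheaf $\cO^\vir$ of the stack $\Mbar=\Mbar_{g,n}(X,\beta)$ of stable maps. The second, due to Abouzaid--McLean--Smith \cite{AMS24}, exists for every closed symplectic manifold. It comes from a global Kuranishi chart $\cK^\sym$, which is obtained by perturbing the Cauchy--Riemann equation, and it produces classes $I_{g,n}(\beta)$ in the orbifold $K$-theory of $\Mbar_{g,n}\times X^n$. We solve the problem of comparing the two theories.

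\begin{theorem}\label{thm:intro,K}
Let $X$ be a smooth complex projective variety with a K\"ahler form, let $g,n\geq 0$ and let $\beta\in H_2(X,\bbZ)$. Denote by $f:\Mbar\to\Mbar_{g,n}\times X^n$ the product of the stabilization and evaluation maps.
\begin{enumerate}
\item We have
\[
I_{g,n}(\beta)=\bigl(\rder f_*\cO^\vir_{\Mbar}\bigr)^{\tp}\quad\text{in } K^0_{\tp}(\Mbar_{g,n}\times X^n).
\]
The equality persists after inserting any algebraic vector bundle on $\Mbar$, for instance a product of cotangent lines (see Theorem \ref{thm:K}).
\item In particular the symplectic classes are algebraic, and the Givental--Lee classes are symplectic deformation invariants, torsion included (see Corollary \ref{cor:invariance}).
\end{enumerate}
\end{theorem}

We deduce this from a comparison of charts, which takes place before any cohomology theory is chosen. A chart is a triple $(T,E,s)$ consisting of a manifold, a vector bundle and a section, all equivariant under a unitary group. Two charts are equivalent if they are related by shrinking, by stabilization, and by homotopies of the section that keep its zero locus fixed.

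\begin{theorem}\label{thm:intro,charts}
Let $\bbR Z$ be a quasi-smooth derived scheme with an action of $GL_m$. Suppose that it is an invariant closed derived subscheme of a smooth quasi-projective variety, with normal bundle $N$.
\begin{enumerate}
\item Propositions \ref{prop:adapted} and \ref{prop:independence}. A topological extension of $N$ has a continuous section which agrees to first order with the equations of $\bbR Z$. Up to equivalence, the resulting chart depends only on $\bbR Z$.
\item Proposition \ref{prop:blowup}. In every complex oriented theory, the localized Euler class of this chart is the push-forward of the top Chern class of an algebraic vector bundle on a divisor.
\item Proposition \ref{prop:Ovir}. In $K$-theory, this class is the topological realization of $\cO^\vir_Z$.
\item Theorem \ref{thm:charts}. Applied to a frame bundle over $\bbR\Mbar_{g,n}(X,\beta)$, the construction gives a global Kuranishi chart $\cK^\alg$. It is equivalent to $\cK^\sym$, compatibly with the stable complex structures.
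\end{enumerate}
\end{theorem}

Thus the Morava-local invariants of \cite{AMS24} are also given by an algebraic formula when the target is projective.

The last statement is proved as follows. The curves which occur in $\cK^\sym$ come with a map to a projective space. Combining it with the Segre embedding, we turn maps to $X$ into \emph{unobstructed} maps to a larger projective space $Y$. The perturbed maps to $Y$ form a manifold $\wh T$. It contains the symplectic thickening $T^\pre$, which consists of perturbed maps to $X$, and a smooth algebraic variety $A$, which consists of holomorphic maps to $Y$. Near the locus of interest we obtain a cartesian square
\begin{equation}\label{diag:intro}
\begin{tikzcd}
Z^\pre\ar[r,hook]\ar[d,hook] & T^\pre\ar[d,hook]\\
A\ar[r,hook] & \wh T,
\end{tikzcd}
\end{equation}
where $Z^\pre$ consists of holomorphic maps to $X$. Restricting the equations of $A$ to $T^\pre$ gives the symplectic chart. Restricting the equations of $T^\pre$ to $A$ gives the algebraic one.
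\medskip

{\bf Outline of the paper.}

In \S\ref{sec:notation} we fix conventions.

In \S\ref{sec:charts} we discuss operations on charts and recall the construction of $\cK^\sym$.

In \S\ref{sec:derived} we define the chart of a quasi-smooth derived scheme and compute its localized Euler class.

In \S\ref{sec:embedding} we build the square \eqref{diag:intro} and compare the two charts that it contains (see Theorem \ref{thm:pre}).

In \S\ref{sec:main} we add the framings, push forward, and prove Theorem \ref{thm:intro,K}.
\medskip

{\bf Historical note.}
For invariants in rational homology, the algebraic and symplectic constructions were identified by Li--Tian \cite{LT99} and by Siebert \cite{Sie99}. Quantum $K$-theory was introduced soon afterwards, but only in algebraic geometry. Givental--Tonita \cite{GT14} and Givental \cite{Giv17} expressed its numerical invariants through cohomological ones. Their formulas rest on Kawasaki's Riemann--Roch theorem and do not see torsion.

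A symplectic counterpart became available with global Kuranishi charts. These were constructed in genus zero in \cite{AMS21}, and in all genera in \cite{AMS24} and by Hirschi--Swaminathan \cite{HS24}. Tang \cite{Tan24} has described the resulting $K$-theoretic class in analytic $K$-homology. Global charts are also the input for the integer-valued invariants of Bai--Xu \cite{BX22} and the bordism-valued invariants of Abouzaid--Bai \cite{AB24}. As far as we know, no general comparison with the algebraic theory has been proved beyond rational homology.
\medskip

{\bf Techniques from earlier work.}
The only analytic input is the gluing theorem, in the form given to it by Swaminathan \cite{Swa21}. Comparing two charts inside a common thickening is the usual way to prove independence of choices \cite{Par16,AMS21,HS24}. The principle that a Kuranishi section should be compared with a normal cone goes back to the graph construction \cite{Ful98} and is central to \cite{Sie99}. Twisting by an ample line bundle on the curve to reach a smooth ambient space is a standard device for maps to projective space (see for example \cite[\S6]{KMMP22}). From Kern--Mann--Manolache--Picciotto \cite{KMMP22} we also use the tangent complex of a derived space of sections, and the computation of a derived push-forward by base change from a birational morphism of smooth spaces.
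\medskip

{\bf Further directions.}
We work with the charts of \cite{AMS24}, because the $K$-theoretic invariants are defined with them. We do not treat the variant of \cite{HS24}. Projectivity of $X$ is used in an essential way in \S\ref{sec:embedding}, so compact K\"ahler targets and orbifold targets would need a different ambient space.

\section{Notation}\label{sec:notation}

\begin{itemize}
\item Schemes and stacks are defined over $\bbC$. Neighbourhoods are taken in the classical topology.
\item We put $\GG=GL_m(\bbC)$ and $G=U(m)$. The Lie algebra of $G$ is $\fg$ and the space of Hermitian matrices is $\fh$, so that $\fg\oplus\fh=\mathfrak{gl}_m$.
\item Except for choices made locally around a point, everything is equivariant: under $\GG$ when it is algebraic, and under $G$ otherwise. We use freely that vector bundles, their sections and isomorphisms, and maps to smooth manifolds extend equivariantly from a closed subset to a neighbourhood.
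\item $\bbR Z$ denotes a derived scheme or stack with truncation $Z$. If it is quasi-smooth, we put $\cO^\vir_Z=\sum_i(-1)^i[\pi_i\cO_{\bbR Z}]$ in the Grothendieck group $G_0$ of coherent sheaves on $Z$. For the derived stack $\bbR\Mbar$ of \cite{STV15} this is Lee's virtual structure sheaf \cite[\S5.4 and \S5.5]{MR21}.
\item $\fM$ is the stack of prestable curves of genus $g$ with $n$ marked points. If $2g-2+n\leq0$, then $\Mbar_{g,n}$ means a point.
\item Let $\pi:\cC\to B$ be a family of prestable curves and let $\fY\to\cC$ be smooth and projective. The derived space of sections is $\bbR\Sec_B(\fY/\cC)$. By \cite[Theorem 3.3.1]{KMMP22} or \cite[\S19.1.4]{Lur18}, the differential of the evaluation map induces an isomorphism
\begin{equation}\label{eq:tangent}
\bbT_{\bbR\Sec_B(\fY/\cC)/B}\simeq\rder\pi_*\ev^*T_{\fY/\cC}.
\end{equation}
\item A \emph{projective orbifold} is a smooth proper Deligne--Mumford stack with projective coarse space. It has the resolution property and is the quotient of a smooth quasi-projective variety by a general linear group \cite[\S4 and \S5]{Kre09}. For a coherent class $\cF$ on it, $\cF^\tp$ is the class of a locally free resolution in topological orbifold $K$-theory.
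\item $\bbE$ is either equivariant $K$-theory $K_G$ or the Borel theory of a commutative complex oriented cohomology theory. We write $\bbE(T|Z)=\bbE^*(T,T\setminus Z)$. A vector bundle $E$ has a Thom class $\Th_E$, whose degree is twisted by $E$ if $E$ is not complex. The Euler class is $e(E)$. In $K$-theory $e(E)=\sum(-1)^i\Lambda^iE^\vee$, as in \cite{AMS24}.
\item A \emph{rel-$C^\infty$ manifold} over $S$ is locally an open subset of $S\times\bbR^k$, with transition maps whose derivatives of all orders along $\bbR^k$ are continuous. Its vertical tangent bundle is $T_{\bullet/S}$. The inverse function theorem holds in this setting (see \cite[\S2.2]{HS24}).
\end{itemize}

\section{Global Kuranishi charts}\label{sec:charts}

The chart of \cite{AMS24} is built in several steps, and the intermediate zero loci are not compact. We set up a language for these steps in \S\ref{ss:equivalence}. We then recall virtual classes in \S\ref{ss:classes} and the chart itself in \S\ref{ss:AMS}.

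\subsection{Charts and equivalences}\label{ss:equivalence}

A \emph{lift} on a topological $G$-manifold $T$ is a vector bundle $\tau_T$ with an isotopy class of isomorphisms to the tangent microbundle. A smooth manifold has a canonical lift. If $T$ is rel-$C^\infty$ over a manifold $S$ with a lift, the fibrewise exponential map gives $T$ the lift $T_{T/S}\oplus\tau_S$, and this rule is compatible with composition (see \cite[\S4]{AMS21}). It applies in particular to a topological vector bundle over $S$ and to its frame bundle. All our manifolds carry lifts obtained in this way.

\begin{definition}\label{def:chart}
A \emph{chart} $\cK=(T,E,s)$ for a $G$-space $Z$ consists of a manifold $T$ with a lift, a vector bundle $E$ on $T$, and a continuous section $s$ with $s^{-1}(0)=Z$. It is \emph{complex} if $\tau_T|_Z$ and $E|_Z$ are given complex structures, considered up to homotopy. Two charts for $Z$ are \emph{equivalent}, written $\cK\sim\cK'$, if they are related by isomorphisms and by the following moves.
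\begin{enumerate}[label=(M\arabic*)]
\item Replace $T$ by a neighbourhood of $Z$.
\item For a complex vector bundle $p:W\to T$ with tautological section $w$, replace $\cK$ by $(W,\,p^*E\oplus p^*W,\,(p^*s,w))$.
\item Deform $s$ through sections whose zero locus is $Z$.
\end{enumerate}
Complex structures are carried along by these moves.
\end{definition}

\begin{construction}\label{con:operations}
Let $\cK=(T,E,s)$ be a chart for $Z$.
\begin{enumerate}
\item For $Z^\circ\subset Z$ open, removing $Z\setminus Z^\circ$ from $T$ gives a chart $\cK|_{Z^\circ}$.
\item Let $\cE$ be a complex vector bundle of rank $m$ on $Z$, and let $\Fr(\cE)\subset\cE\otimes\bbC^m$ be its frame bundle, with the diagonal action. Extend $\cE$ to a neighbourhood of $Z$ and pull $\cK$ back to the frame bundle of the extension. This is a chart $\Fr(\cK)$ for $\Fr(\cE)$.
\item Let $s'$ be a section of a vector bundle $E'$ on $Z$. Extend both to a neighbourhood of $Z$ and put $\cK[s']=(T,E\oplus E',(s,s'))$. This is a chart for the zero locus of $s'$ in $Z$.
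\end{enumerate}
\end{construction}

Two extensions of a bundle are isomorphic near $Z$ by an isomorphism which is the identity on $Z$. The segment between two extensions of $s'$ is a move (M3). So the three operations are well defined up to equivalence. They take each move to a move of the same kind, and therefore preserve equivalence.

\begin{lemma}\label{lem:reduction}
Let $(T,E_1\oplus E_2,(s_1,s_2))$ be a complex chart for $Z$, where $T$ is rel-$C^\infty$ over a complex manifold $S$. Assume that $E_2$ and $s_2$ are rel-$C^\infty$. Assume also that the vertical derivative of $s_2$ is surjective along $T_1=s_2^{-1}(0)$ and is a map of complex bundles along $Z$. Then the chart is equivalent to $(T_1,E_1|_{T_1},s_1|_{T_1})$.
\end{lemma}

\begin{proof}
Choose an invariant fibrewise Riemannian metric. After shrinking $T$, its exponential map gives a rel-$C^\infty$ tubular projection $p:T\to T_1$. Identify $E_i$ with $p^*(E_i|_{T_1})$, by a rel-$C^\infty$ isomorphism when $i=2$. By the inverse function theorem, $s_2$ identifies a neighbourhood of $T_1$ with a neighbourhood of the zero section of $E_2|_{T_1}$, and it becomes the tautological section. The segment from $s_1$ to $p^*(s_1|_{T_1})$ is constant on $T_1$, so it is a move (M3). What remains is an open part of the stabilization of $(T_1,E_1,s_1)$ by $E_2$. The complex structures match, since $0\to\tau_{T_1}\to\tau_T\to E_2\to0$ is complex along $Z$ and its splittings form a convex set.
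\end{proof}

\subsection{Virtual classes}\label{ss:classes}

Let $\cK_0$ be a complex chart for $Z_0$. Let $\mu:Z_0\to\fh$ be a map whose zero set $Z$ is compact and has finite stabilizers, and write $\cK_0[\mu]=(T,E,s)$. After shrinking, $[T/G]$ is an orbifold. The virtual bundle $\tau_T-E-\fg$ is complex, because $\fg\oplus\fh=\mathfrak{gl}_m$. So $\cK_0[\mu]$ is a stably complex \emph{global Kuranishi chart} for $[Z/G]$.

A map $f$ from $[Z/G]$ to a projective orbifold $\cW$ extends to a neighbourhood in $[T/G]$, uniquely up to homotopy. The invariant that \cite{AMS24} attaches to these data is, up to Poincar\'e duality on $\cW$, the class
\begin{equation}\label{eq:class}
f_!\bigl(s^*\Th_E\bigr).
\end{equation}
Here $s^*\Th_E\in\bbE(T|Z)$ has compact support, and the stable complex structure matches its twist with the one required by $f_!$. To define $f_!$ one multiplies $T$ by a representation and smooths it. The lift determines the smoothing up to stable isotopy \cite{Las79}. The class \eqref{eq:class} is unchanged by (M1), (M2) and (M3), by excision, the Thom isomorphism and homotopy invariance respectively. The same is true if we multiply $s^*\Th_E$ by the class of a vector bundle on $Z$.

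In $K$-theory, $f_!$ is defined through the invariant part of Atiyah's transverse index, which is Kawasaki's orbifold index \cite[\S2.3 and \S3]{AMS24}. We need only the following properties. The push-forward is functorial, homotopy invariant and compatible with extension by zero. For a representable map it is the equivariant Gysin map. For a projection $\cP\times\cW\to\cW$, with $\cP$ a compact complex orbifold, it is the index of the family of twisted Dolbeault operators.

\subsection{The chart of Abouzaid--McLean--Smith}\label{ss:AMS}

We recall the construction of \cite[\S4]{AMS24}. Its invariants do not depend on the tame almost complex structure or on the auxiliary data. We may therefore use the integrable complex structure of $X$, and a holomorphic polarization with its Chern connection.

\subsubsection{Framed maps}
Let $L$ be the cube of a very ample line bundle, and let $X\subset\bbP^r$ be the embedding that it defines. For a stable map $u:C\to X$ in $\Mbar$, put
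\[
L_u=(\omega_C^{\log}\otimes u^*L)^{\otimes k}.
\]
Fix $k$ so large that every $L_u$ is very ample and has $H^1(L_u)=0$. Let $d=\deg L_u$ and $m=d+1-g$. The spaces $H^0(L_u)$ form a vector bundle $\cE$ of rank $m$ on $\bbR\Mbar$. We denote its frame bundle by $\bbR M$, so that $\Mbar=[M/\GG]$.

Let $B\subset\Mbar_{g,n}(\bbP^{m-1},d)$ be the locus of maps $\phi_b:C_b\to\bbP^{m-1}$ which have no automorphisms and satisfy $H^1(\phi_b^*\cO(1))=0$. It is a quasi-projective variety, smooth over $\fM$. Let $\pi:\cC\to B$ be the universal curve. A frame $F=(F_1,\dots,F_m)$ defines an embedding $\phi_F=[F_1:\dots:F_m]$, and hence a morphism
\[
\psi:\bbR M\to B,\qquad (u,F)\mapsto\phi_F.
\]
We put
\[
\bbR Z^\pre=B\times_\fM\bbR\Mbar,\qquad \bbR Z^\fr=B\times_\fM\bbR M,\qquad B_2=B\times_\fM B.
\]
A point of $Z^\pre$ is a pair $(b,u)$ with $u:C_b\to X$ stable, and $Z^\fr$ is the frame bundle of $\cE$ over $Z^\pre$. The smooth quasi-projective variety $B_2$ parametrizes curves with two maps to $\bbP^{m-1}$. Let $\Delta\cong B$ be the locus where the two maps agree, and let
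\[
\rho=\mathrm{id}\times\psi:\bbR Z^\fr\to B_2.
\]
Then $\rho^{-1}(\Delta)$ is the graph of $\psi$, which we identify with $\bbR M$. On a tubular neighbourhood of $\Delta$ we have the tautological section $s_\Delta$ of the pulled back normal bundle.

The auxiliary data of \cite{AMS24} include metrics on the domain curves. We use only that they give $\cE$ a continuous Hermitian metric over $\Mbar$. Let $H_F$ be the Gram matrix of a frame $F$. The zero set of $\log H:M\to\fh$ is the compact space $M_U$ of unitary frames, and $[M_U/G]=\Mbar$.

\subsubsection{Perturbed maps}
Let $\cC^\circ\subset\cC$ be the complement of the nodes. Let $X'$ be a compact complex manifold, let $V$ be a finite-dimensional complex representation of $G$, and let
\[
\lambda:V\to C_c^\infty\bigl(\cC^\circ\times X',\ \Omega^{0,1}_{\cC^\circ/B}\otimes T_{X'}\bigr)
\]
be complex linear and equivariant. A \emph{solution} is a triple $(b,u,\eta)$, with $b\in B$, $\eta\in V$ and $u:C_b\to X'$ smooth, such that
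\begin{equation}\label{eq:CR}
\bar\partial u+\lambda(\eta)|_{\mathrm{graph}(u)}=0.
\end{equation}
Solutions are topologized by $\eta$ and by the Hausdorff distance between graphs. A solution is \emph{regular} if the linearization of \eqref{eq:CR} in $(u,\eta)$ is surjective. When $\eta=0$, this linearization is the complex linear operator
\begin{equation}\label{eq:linear}
(\xi,\eta')\longmapsto\bar\partial\xi+\lambda(\eta')|_{\mathrm{graph}(u)},\qquad \xi\in\Gamma(C_b,u^*T_{X'}),\ \eta'\in V.
\end{equation}

\begin{theorem}[{\cite[\S3]{Swa21}; see also \cite[Appendix B]{Par16}}]\label{thm:gluing}
The regular solutions form an open subset of the space of solutions. This subset is a rel-$C^\infty$ manifold over $B$, whose vertical tangent spaces are the kernels of the linearizations. Its evaluation map is rel-$C^\infty$, and every rel-$C^\infty$ family of regular solutions is induced by a unique rel-$C^\infty$ map to it.
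\end{theorem}

Take $X'=X$. Let $Z^\circ\subset Z^\pre$ be the open set of pairs $(b,u)$ for which $(b,u,0)$ is regular. One chooses $\lambda$ so that $Z^\circ$ contains the image of $M_U$. Let $T^\pre$ be a neighbourhood of $Z^\circ$ in the manifold of regular solutions, such that $T^\pre\cap\{\eta=0\}=Z^\circ$. Then
\[
\cK^\pre=(T^\pre,V,\eta)
\]
is a chart for $Z^\circ$. It is complex by \eqref{eq:linear}.

\subsubsection{The chart}
The thickening of \cite{AMS24} consists of quadruples $(b,u,\eta,F)$, where $(b,u,\eta)\in T^\pre$ and $F$ is a frame of $H^0(L_u)$ with $(\phi_b,\phi_F)$ close to $\Delta$. Its section imposes the three conditions $\eta=0$, $\phi_b=\phi_F$ and $H_F=1$. In the notation of Construction \ref{con:operations}, it is the chart
\begin{equation}\label{eq:Ksym}
\cK^\sym=\Fr(\cK^\pre)\,[\rho^*s_\Delta]\,[\log H]
\end{equation}
for $M_U$. Here we first restrict to the open set on which $\rho^*s_\Delta$ is defined.

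For a general almost complex structure, the stable complex structure of the chart is obtained by deforming the linearized operator to its complex linear part. Along $Z^\circ$ this deformation is constant, by \eqref{eq:linear}. So it gives the structure described in \S\ref{ss:classes}. The class $I_{g,n}(\beta)$ is the class \eqref{eq:class} of $\cK^\sym$.

\section{The chart of a quasi-smooth derived scheme}\label{sec:derived}

Throughout this section $\bbR Z\subset A$ is an equivariant closed embedding of a quasi-smooth derived scheme in a smooth quasi-projective variety. We construct a complex chart for $Z$ in \S\ref{ss:adapted}, show that it does not depend on $A$ in \S\ref{ss:independence}, and compute its class in \S\ref{ss:euler}.

\subsection{Adapted sections}\label{ss:adapted}

Let $I$ be the ideal of $Z$ in $A$. We have $\bbL_{\bbR Z/A}|_Z=N^\vee[1]$ for a vector bundle $N$ on $Z$, say of rank $q$. The map to $\bbL_{Z/A}$ gives a surjection
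\[
N^\vee\to I/I^2.
\]
A \emph{system of equations} at $z\in Z$ is a pair $(\ell,h)$, where $\ell=(\ell_1,\dots,\ell_q)$ is a local holomorphic frame of $N^\vee$ and $h_j\in I$ is a local holomorphic function lifting the image of $\ell_j$. By Nakayama's lemma, the $h_j$ generate $I$ near $z$.

\begin{definition}\label{def:adapted}
Let $\wt N$ be a topological complex vector bundle which extends $N$ to a neighbourhood of $Z$. A continuous section $\sigma$ of $\wt N$ is \emph{adapted} if, for every $z\in Z$,
\begin{equation}\label{eq:adapted}
\wt\ell(\sigma(a))=h(a)+o(|h(a)|)\qquad\text{as } a\to z.
\end{equation}
Here $(\ell,h)$ is a system of equations at $z$, and $\wt\ell$ is a continuous local frame of $\wt N^\vee$ extending $\ell$.
\end{definition}

The condition does not depend on $(\ell,h)$ or on $\wt\ell$. Indeed, for another choice there is an invertible holomorphic matrix $R$ near $z$ with $\ell'=R\ell$ on $Z$. The entries of $h'-Rh$ lie in $I^2$, so
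\begin{equation}\label{eq:change}
h'=Rh+O(|h|^2)\qquad\text{and}\qquad\wt\ell'=(R+o(1))\,\wt\ell .
\end{equation}

\begin{proposition}\label{prop:adapted}
Equivariant adapted sections exist. Each of them has zero locus $Z$ on some neighbourhood $U$ of $Z$. The complex chart $(U,\wt N,\sigma)$ is independent of $\wt N$ and $\sigma$ up to equivalence.
\end{proposition}

\begin{proof}
Locally, $\wt\ell^{-1}(h)$ is adapted. Condition \eqref{eq:adapted} is preserved by convex combinations with continuous coefficients, so a partition of unity gives an adapted section $\sigma$ near $Z$.

The translates of $\sigma$ by $G$ satisfy \eqref{eq:adapted} at $z$ uniformly. To see this near $\gamma\in G$, pull back a system at $z$ and a system at $\gamma z$ to $\GG\times A$, by the projection and by the action respectively, and apply \eqref{eq:change} at $(\gamma,z)$. Since $G$ is compact, the average of the translates is adapted.

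By \eqref{eq:adapted} we have $|\wt\ell(\sigma)-h|\leq|h|/2$ near $z$. So $\sigma$ and $h$ have the same zeros there. If two sections satisfy this inequality, then so does every section on the segment between them, and this segment is a move (M3). Finally, any two extensions of $N$ are isomorphic near $Z$.
\end{proof}

\begin{remark}\label{rem:pullback}
Let $A'\to A$ be smooth and put $\bbR Z'=\bbR Z\times_AA'$. Systems of equations pull back to systems of equations. Hence the pull-back of an adapted section for $\bbR Z\subset A$ is adapted for $\bbR Z'\subset A'$.
\end{remark}

\subsection{Independence of the embedding}\label{ss:independence}

\begin{proposition}\label{prop:independence}
Up to equivalence, the chart of Proposition \ref{prop:adapted} does not depend on the embedding of $\bbR Z$. We denote it by $\cK(\bbR Z)$.
\end{proposition}

\begin{proof}
Let $\bbR Z\subset A'$ be a second embedding. By symmetry it is enough to compare $A$ with $A''=A\times A'$. Let $\pr:A''\to A$ be the projection. The normal bundles fit in an exact sequence
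\[
0\to T_{A'}|_Z\to N''\to N\to0,
\]
in which the first map is the derivative of the equations along $A'$. Choose a continuous complex splitting. Extend $Z\to A'$ to a continuous map $\kappa:U\to A'$, and take $\wt N''=\pr^*(\wt N\oplus\kappa^*T_{A'})$. An invariant metric on $A'$ gives a map
\[
(a,\xi)\longmapsto(a,\exp_{\kappa(a)}\xi)
\]
from a neighbourhood of the zero section of $\kappa^*T_{A'}$ onto a neighbourhood of $Z$ in $A''$. It is a rel-$C^\infty$ isomorphism over $U$, so it respects the lifts. We use $(a,\xi)$ as coordinates.

Let $\sigma$ be adapted on $A$ and let $(\sigma_1,\sigma_2)$ be adapted on $A''$. Complete a system of equations $(\ell,h)$ on $A$ to a system $((\ell,\ell'),(h,h'))$ on $A''$. Both $\wt\ell(\sigma_1)$ and $\wt\ell(\pr^*\sigma)$ equal $h+o(|(h,h')|)$. Hence $(\pr^*\sigma,\sigma_2)$ is also adapted.

For $a\in Z$ we have $h(a)=0$ and $\sigma(a)=0$. We also have $h'(a,\xi)=\ell'(\xi)+O(|\xi|^2)$, locally uniformly in $a$. So \eqref{eq:adapted} gives
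\[
\sigma_2(a,\xi)=\xi+o(|\xi|)\qquad\text{as }(a,\xi)\to(z,0)\text{ with }a\in Z.
\]
Consider the sections $(\pr^*\sigma,\,(1-t)\sigma_2+t\xi)$ for $t\in[0,1]$. The first component vanishes only when $a\in Z$. For such $a$, and in a neighbourhood of $Z$ which is independent of $t$, the second vanishes only when $\xi=0$. So this is a move (M3). At $t=1$ we obtain an open part of the stabilization of $(U,\wt N,\sigma)$ by $\kappa^*T_{A'}$.
\end{proof}

\subsection{The localized Euler class and the virtual structure sheaf}\label{ss:euler}

By Proposition \ref{prop:independence} we may replace $A$ by its product with a line. In this subsection we therefore assume that
\begin{equation}\label{eq:line}
A=A_0\times\bbA^1\qquad\text{and}\qquad\bbR Z\subset A_0\times\{0\},
\end{equation}
with the trivial action on $\bbA^1$. Then $Z$ is nowhere dense in $A$, and we can take $\wt N$ with a trivial summand. We put
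\[
\eu(\bbR Z)=\sigma^*\Th_{\wt N}\in\bbE(U|Z)=\bbE(A|Z).
\]

Functorial principalization \cite[Chapter 3]{Kol07} gives an equivariant projective morphism $p:\wt A\to A$ with the following properties: $\wt A$ is smooth, $p$ is an isomorphism over $A\setminus Z$, and $I\cdot\cO_{\wt A}=\cO(-D)$ for a divisor $D$. The surjection $p^*N^\vee\to\cO_D(-D)$ defines an algebraic vector bundle
\[
Q=p^*N/\cO_D(D)
\]
on $D$. Let $s_D$ be the canonical section of $\cO(D)$, and put $[D]=s_D^*\Th_{\cO(D)}\in\bbE(\wt A|D)$.

\begin{proposition}\label{prop:blowup}
We have $\eu(\bbR Z)=p_!\bigl(e(Q)\cdot[D]\bigr)$ in $\bbE(A|Z)$.
\end{proposition}

\begin{proof}
Let $x\in D$ and trivialize $\cO(D)$ near $x$. For a system of equations at $p(x)$ we have $p^*h=s_D\,c$, where $c$ is holomorphic and $c(x)\neq0$. By \eqref{eq:adapted},
\[
\wt\ell(p^*\sigma)/s_D=c+o(1)
\]
as we approach $x$ from outside $D$. Hence $p^*\sigma/s_D$ extends to a continuous embedding of bundles $\cO(D)\to p^*\wt N$ on $p^{-1}(U)$. Along $D$ it is the embedding which defines $Q$. Choosing a complement $\wt Q$, we get $p^*\wt N=\cO(D)\oplus\wt Q$ and $p^*\sigma=(s_D,0)$. Therefore $p^*\eu(\bbR Z)=e(Q)\cdot[D]$, and the projection formula gives
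\[
p_!\bigl(e(Q)\cdot[D]\bigr)=p_!(1)\cdot\eu(\bbR Z).
\]
The class $p_!(1)-1$ vanishes on $A\setminus Z$, so it comes from some $\gamma\in\bbE(A|Z)$. In a product of two classes supported on $Z$ we may forget the support of either factor. Thus
\[
(p_!(1)-1)\cdot\eu(\bbR Z)=\gamma\cdot\eu(\bbR Z)=\gamma\cdot e(\wt N).
\]
This is zero because $\wt N$ has a trivial summand.
\end{proof}

We now take $\bbE=K_G$. Let $Z$ be any invariant closed subscheme of a smooth quasi-projective $\GG$-variety $A$. An equivariant coherent sheaf on $Z$ has a finite resolution by equivariant vector bundles on $A$. This resolution is exact outside $Z$, and its difference class defines a homomorphism
\[
\alpha_A:G_0^{\GG}(Z)\to K_G(A|Z).
\]
We use the Riemann--Roch theorem of Baum--Fulton--MacPherson, in its equivariant form.

\begin{theorem}[\cite{BFM79,Tho88}]\label{thm:BFM}
Let $p:A'\to A$ be an equivariant morphism of smooth quasi-projective varieties which restricts to a proper morphism $Z'\to Z$ of invariant closed subschemes. Then $p_!\,\alpha_{A'}(\cF)=\alpha_A(\rder p_*\cF)$ for all $\cF\in G_0^\GG(Z')$.
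\end{theorem}

It follows that, for an equivariant vector bundle $\cV$ on $Z$,
\begin{equation}\label{eq:module}
\alpha_A(\cV\otimes\cF)=\cV\cdot\alpha_A(\cF).
\end{equation}
This is clear when $\cV$ extends algebraically to $A$. In general $\cV$ is a quotient of the restriction of a bundle on $A$. So $Z$ lifts to a Grassmann bundle over $A$ on which $\cV$ extends, and we push the equality forward from there.

\begin{proposition}\label{prop:Ovir}
We have $\eu(\bbR Z)=\alpha_A(\cO^\vir_Z)$ in $K_G(A|Z)$.
\end{proposition}

\begin{proof}
The class $[D]$ is that of the complex $\cO(-D)\to\cO$, so it equals $\alpha_{\wt A}(\cO_D)$. By Proposition \ref{prop:blowup}, Theorem \ref{thm:BFM} and \eqref{eq:module},
\begin{equation}\label{eq:euK}
\eu(\bbR Z)=\alpha_A\Bigl(\sum_i(-1)^i\,\rder p_*\Lambda^iQ^\vee\Bigr).
\end{equation}

Let $\bbR D=\bbR Z\times^h_A\wt A$, whose truncation is $D$. Since $p$ is a projective birational morphism of smooth varieties, $\rder p_*\cO_{\wt A}=\cO_A$. As in \cite[\S7.2]{KMMP22}, derived base change gives $\rder p_*\cO_{\bbR D}=\cO_{\bbR Z}$. Hence
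\[
\cO_Z^\vir=\sum_i(-1)^i\,\rder p_*\bigl[\pi_i\cO_{\bbR D}\bigr].
\]

Locally $\cO_{\bbR D}$ is the Koszul complex of $q$ functions which generate the ideal of $D$. After a change of basis these are $(s_D,0,\dots,0)$. So multiplication gives isomorphisms $\Lambda^i\pi_1\cO_{\bbR D}\cong\pi_i\cO_{\bbR D}$. The cotangent triangle of $D\to\bbR D\to\wt A$ yields an exact sequence
\[
0\to\pi_1\cO_{\bbR D}\to p^*N^\vee\to\cO_D(-D)\to0.
\]
Thus $\pi_i\cO_{\bbR D}=\Lambda^iQ^\vee$, and the sum in \eqref{eq:euK} is $\cO^\vir_Z$.
\end{proof}

\section{A common thickening}\label{sec:embedding}

We return to the setting of \S\ref{ss:AMS}. In \S\ref{ss:constructions} we construct
\begin{enumerate}
\item a smooth quasi-projective variety $A$ containing $\bbR Z^\pre$,
\item a rel-$C^\infty$ manifold $\wh T$ over $B$ containing both $A$ and $T^\pre$.
\end{enumerate}
In \S\ref{ss:properties} we show that $\bbR Z^\pre\subset A$ and $T^\pre\subset\wh T$ have the same normal bundle along $Z^\circ$, and that they are cut out by the same functions.

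\subsection{Constructions}\label{ss:constructions}

Let $Y=\bbP(\bbC^m\otimes\bbC^{r+1})$, with $\GG$ acting on the first factor. Put $\fX=\cC\times X$ and $\fY=\cC\times Y$. The Segre map defines an equivariant closed embedding over $\cC$,
\[
\jmath:\fX\to\fY,\qquad(c,x)\mapsto(c,\ \phi(c)\otimes x),
\]
where $\phi:\cC\to\bbP^{m-1}$ is the universal map. Let $\cN$ be its normal bundle. We regard a map $u:C_b\to X$ as a section of $\fX$. It gives a map $\jmath u:C_b\to Y$.

\begin{construction}[The variety $A$]\label{con:A}
For a holomorphic map $v:C_b\to Y$, put
\[
L_v=\bigl(\omega_{C_b}^{\log}\otimes v^*\cO(1)\otimes\phi_b^*\cO(-1)\bigr)^{\otimes k}.
\]
Consider the open part of $\bbR\Sec_B(\fY/\cC)$ where $v$ has degree $d+L\cdot\beta$ and
\[
H^1(v^*T_Y)=0,\qquad H^1(L_v)=0.
\]
By \eqref{eq:tangent} it is smooth over $B$, so it is a quasi-projective variety. The map $\jmath$ induces a closed embedding $\bbR\Sec_B(\fX/\cC)\to\bbR\Sec_B(\fY/\cC)$, and $\bbR Z^\pre$ is open in its source. We define $A$ by removing from our variety the closed set $\Sec_B(\fX/\cC)\setminus Z^\pre$. The spaces $H^0(L_v)$ form a vector bundle $\cE_A$ on $A$.
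\end{construction}

\begin{construction}[The manifold $\wh T$]\label{con:That}
Along $\fX$, the bundle $T_X$ is a subbundle of $T_Y$. Extend the sections $\lambda(\eta)$, for $\eta$ in a basis of $V$, from $\cC^\circ\times X$ to compactly supported sections on $\cC^\circ\times Y$. Averaging over $G$, we obtain an equivariant complex linear map
\[
\wh\lambda:V\to C_c^\infty\bigl(\cC^\circ\times Y,\ \Omega^{0,1}_{\cC^\circ/B}\otimes T_Y\bigr)\qquad\text{with}\qquad\wh\lambda(\eta)|_{\fX}=\lambda(\eta).
\]
Let $\wh T$ be the manifold of regular solutions $(b,v,\eta)$ of \eqref{eq:CR} for the pair $(Y,\wh\lambda)$.
\end{construction}

Since $\jmath$ is holomorphic, $(b,u,\eta)$ is a solution for $(X,\lambda)$ if and only if $(b,\jmath u,\eta)$ is a solution for $(Y,\wh\lambda)$.

\subsection{Properties}\label{ss:properties}

\begin{lemma}\label{lem:A}
We have a closed embedding $\bbR Z^\pre\subset A$, and $\cE_A$ restricts to $\cE$. The fibre of the normal bundle at $z=(b,u)$ is
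\[
N_z=H^0(C_b,u^*\cN).
\]
\end{lemma}

\begin{proof}
Let $v=\jmath u$. Then $v^*\cO(1)=\phi_b^*\cO(1)\otimes u^*L$, and this holds in families. Hence $L_v=L_u$. The bundle $u^*L$ is globally generated. By the Euler sequence, $v^*T_Y$ is therefore a quotient of a sum of copies of $\phi_b^*\cO(1)$. On a curve $H^1$ is right exact, so $H^1(v^*T_Y)=0$. Thus $v\in A$, and the embedding is closed by the definition of $A$.

The exact sequence
\begin{equation}\label{eq:normal}
0\to u^*T_X\to v^*T_Y\to u^*\cN\to0
\end{equation}
shows that $H^1(u^*\cN)=0$. Applying \eqref{eq:tangent} to $\fX$ and to $\fY$, we find $\bbT_{\bbR Z^\pre/A}[1]=\rder\pi_*\ev^*\cN$. This gives the last statement.
\end{proof}

We can write down equations for this embedding. Fix $z=(b,u)\in Z^\pre$. A section of $u^*\cN$ which vanishes at every smooth point of $C_b$ is zero. So there are smooth points $x_1,\dots,x_q\in C_b$, and holomorphic functions $y_j$ on $\fY$ near $\jmath u(x_j)$ which vanish on $\fX$, such that the functionals
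\[
\ell_j(\nu)=dy_j\bigl(\nu(x_j)\bigr),\qquad\nu\in H^0(C_b,u^*\cN),
\]
form a basis of $N_z^\vee$. Extend each $x_j$ to a local holomorphic section of $\cC\to B$. The same formula then defines a frame $\ell$ of $N^\vee$ near $z$. For a map $v':C_{b'}\to Y$ close to $\jmath u$, holomorphic or not, we put
\begin{equation}\label{eq:h}
h_j(b',v')=y_j\bigl(x_j(b'),\,v'(x_j(b'))\bigr).
\end{equation}

\begin{lemma}\label{lem:equations}
The pair $(\ell,h|_A)$ is a system of equations for $\bbR Z^\pre\subset A$ at $z$.
\end{lemma}

\begin{proof}
The evaluation maps form a commutative square
\[
\begin{tikzcd}
\cC\times_B\bbR Z^\pre\ar[r,"\ev"]\ar[d,hook] & \fX\ar[d,hook,"\jmath"]\\
\cC\times_BA\ar[r,"\ev"] & \fY.
\end{tikzcd}
\]
By functoriality of the cotangent complex, it induces maps
\[
\ev^*\cN^\vee\to\pi^*N^\vee\to\pi^*(I/I^2)
\]
whose composite is the pull-back of functions. By \eqref{eq:tangent}, the first map is dual to the evaluation of sections $\pi^*\pi_*\ev^*\cN\to\ev^*\cN$. Restrict to the section $x_j$. The class of $y_j$ is sent first to $\ell_j$ and then to the class of $h_j$.
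\end{proof}

\begin{lemma}\label{lem:That}
After shrinking $T^\pre$ and $\wh T$ around $Z^\circ$, the following hold.
\begin{enumerate}
\item The vertical derivative of $\eta:\wh T\to V$ is surjective along $\eta^{-1}(0)$. This zero set is an open subset $A^\circ$ of $A$, with its usual rel-$C^\infty$ structure, and $A^\circ\cap Z^\pre=Z^\circ$.
\item The map $\jmath$ identifies $T^\pre$ with a closed rel-$C^\infty$ submanifold of $\wh T$, and $T^\pre\cap A^\circ=Z^\circ$.
\item For $z=(b,u)\in Z^\circ$, sending $(\xi,\eta')$ to the image of $\xi$ in $u^*\cN$ gives an exact sequence of complex vector spaces
\[
0\to T_{T^\pre/B,z}\to T_{\wh T/B,z}\to N_z\to0.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
At a point $(b,v)$ of $A$ we have $H^1(v^*T_Y)=0$, so $\bar\partial$ alone is surjective in \eqref{eq:linear}. Hence $(b,v,0)$ is regular, and the vertical derivative of $\eta$ is surjective there with kernel $H^0(v^*T_Y)=T_{A/B}$. By Theorem \ref{thm:gluing}, the universal map over $A$ defines an injective rel-$C^\infty$ map $A\to\wh T$. By the inverse function theorem it is an isomorphism onto an open subset of $\eta^{-1}(0)$. We remove the closed set $\eta^{-1}(0)\setminus A$ from $\wh T$.

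Regularity is an open condition. So after shrinking $T^\pre$, the map $\jmath$ sends it into $\wh T$. This map is rel-$C^\infty$ by Theorem \ref{thm:gluing}, and its vertical derivative is injective. It is a homeomorphism onto an open subset of the closed set $\Sigma\subset\wh T$ of solutions whose graph lies in $\fX$. We remove $\Sigma\setminus T^\pre$ from $\wh T$. Since $\Sigma\cap A=Z^\pre$, this proves (1) and (2).

For (3), recall that $\wh\lambda(\eta')$ takes values in $T_X$ along $\fX$. So \eqref{eq:normal} gives a short exact sequence of operators: the operator \eqref{eq:linear} for $X$, the operator \eqref{eq:linear} for $Y$, and $\bar\partial$ on $u^*\cN$. The first one is surjective because $z\in Z^\circ$. By the snake lemma, the sequence of kernels is exact.
\end{proof}

\begin{theorem}\label{thm:pre}
We have an equivalence of complex charts
\[
\cK^\pre\sim\cK(\bbR Z^\pre)|_{Z^\circ}.
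\]
\end{theorem}

\begin{proof}
Let $W$ be the vertical normal bundle of $T^\pre$ in $\wh T$. By Lemma \ref{lem:That}(3) we have $W|_{Z^\circ}=N|_{Z^\circ}$. After shrinking, we extend this complex structure to $W$. Using a fibrewise exponential map, identify a neighbourhood of $T^\pre$ in $\wh T$ with a neighbourhood of the zero section of $W$, and replace $\wh T$ by it. We write its points as $(t,w)$, with $t\in T^\pre$ and $w\in W_t$. Let $\wh W$ be the pull-back of $W$ to $\wh T$. Then
\[
\wh\cK=\bigl(\wh T,\ V\oplus\wh W,\ (\eta,w)\bigr)
\]
is a complex chart for $Z^\circ$. Lemma \ref{lem:reduction} applies over $B$ to each of the two components $w$ and $\eta$. It gives
\[
\cK^\pre=(T^\pre,V,\eta)\ \sim\ \wh\cK\ \sim\ \bigl(A^\circ,\ \wh W|_{A^\circ},\ w|_{A^\circ}\bigr).
\]
The bundle $\wh W|_{A^\circ}$ extends $N$. By the uniqueness argument in Proposition \ref{prop:adapted}, it remains to prove that $w|_{A^\circ}$ is adapted.

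Fix $z\in Z^\circ$ and take the system of equations of Lemma \ref{lem:equations}. Formula \eqref{eq:h} defines $h$ on a neighbourhood of $z$ in $\wh T$. It is rel-$C^\infty$ because the evaluation map is. It vanishes on $T^\pre$ because each $y_j$ vanishes on $\fX$. Its vertical derivative at $z$ is
\[
(\xi,\eta')\longmapsto\bigl(dy_j(\xi(x_j))\bigr)_{j=1,\dots,q},
\]
which induces $\ell$ on $W_z=N_z$. So $h(t,0)=0$, and the derivative $\partial_wh(t,w)$ is continuous and equals $\ell$ at $(z,0)$. Integrating this derivative along the segment from $(t,0)$ to $(t,w)$, we obtain
\[
h(t,w)=\wt\ell(w)+o(|w|)\qquad\text{as }(t,w)\to(z,0).
\]
Since $\ell$ is an isomorphism, $|w|$ and $|h|$ are comparable near $z$. Hence $\wt\ell(w)=h+o(|h|)$. The restriction of this estimate to $A^\circ$ is \eqref{eq:adapted}.
\end{proof}

\section{Main theorem}\label{sec:main}

In \S\ref{ss:charts,equal} we apply the operations of \eqref{eq:Ksym} to both sides of Theorem \ref{thm:pre}. In \S\ref{ss:pushforward} we compute the resulting class in $K$-theory.

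\subsection{Equivalence of the charts}\label{ss:charts,equal}

Let $P=\Fr(\cE_A)$. It is a quasi-projective variety, smooth over $B$. By Lemma \ref{lem:A} we have $\bbR Z^\fr=\bbR Z^\pre\times_AP$. Hence there are closed embeddings
\[
\bbR M\subset\bbR Z^\fr\subset P,
\]
and the projection $P\to B$ restricts to $\psi$ on $\bbR M$. In particular the chart $\cK(\bbR M)$ is defined.

\begin{definition}
The \emph{algebraic chart} of $\Mbar=[M_U/G]$ is $\cK^\alg=\cK(\bbR M)[\log H]$.
\end{definition}

It depends only on the derived stack $\bbR\Mbar$ and the Hermitian vector bundle $\cE$.

\begin{theorem}\label{thm:charts}
For all $g$, $n$ and $\beta$, the charts $\cK^\sym$ and $\cK^\alg$ are equivalent. The equivalence is the identity on $M_U$ and respects the stable complex structures.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:pre}, and by Remark \ref{rem:pullback} applied to $P\to A$, we have
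\begin{equation}\label{eq:framed}
\Fr(\cK^\pre)\sim\cK(\bbR Z^\fr)
\end{equation}
over the preimage of $Z^\circ$. This preimage is an open subset of $Z^\fr$ containing $M_U$.

By Proposition \ref{prop:independence} we may compute the right-hand side with another embedding. Put
\[
P_2=B\times_\fM P=B_2\times_BP,
\]
where $B_2\to B$ is the second projection. This is a quasi-projective variety, and it is smooth over both $P$ and $B_2$. Since $\bbR Z^\fr=B\times_\fM\bbR M$, we have a diagram with homotopy cartesian squares
\[
\begin{tikzcd}
\bbR Z^\fr\ar[r,hook]\ar[d] & P_2\ar[r,"\bar\rho"]\ar[d,"\pr"] & B_2\ar[d]\\
\bbR M\ar[r,hook] & P\ar[r] & B.
\end{tikzcd}
\]
The composite of the top row is $\rho$. Let $\sigma$ be an adapted section of $\wt N$ for $\bbR M\subset P$. By Remark \ref{rem:pullback}, $\pr^*\sigma$ is adapted for $\bbR Z^\fr\subset P_2$. So, on a neighbourhood of $M$ in $P_2$, the chart $\cK(\bbR Z^\fr)[\rho^*s_\Delta]$ is given by the section
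\[
(\pr^*\sigma,\ \bar\rho^*s_\Delta).
\]
The second component is smooth. It vanishes transversely on $\bar\rho^{-1}(\Delta)$, with complex linear derivative, because $\bar\rho$ is a holomorphic submersion. The map $\pr$ identifies $\bar\rho^{-1}(\Delta)$ with $P$. Lemma \ref{lem:reduction}, with $S$ a point, gives
\[
\cK(\bbR Z^\fr)[\rho^*s_\Delta]\sim\cK(\bbR M).
\]
Together with \eqref{eq:framed}, this shows that $\Fr(\cK^\pre)[\rho^*s_\Delta]$ and $\cK(\bbR M)$ are equivalent complex charts over a neighbourhood of $M_U$ in $M$. We conclude by applying $[\log H]$ to both.
\end{proof}

\begin{remark}
By Theorem \ref{thm:charts} and Proposition \ref{prop:blowup}, the symplectic virtual class in the theory $\bbE$ is represented by $p_!(e(Q)\cdot[D])\cdot(\log H)^*\Th_\fh$. Here $D$ and $Q$ come from a principalization of the ideal of $M$ in $P\times\bbA^1$. This is the algebraic formula for the Morava-local classes announced in the introduction.
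\end{remark}

\subsection{Push-forward in $K$-theory}\label{ss:pushforward}

Write $\cK^\sym=(T,E,s)$.

\begin{theorem}\label{thm:K}
Let $f:\Mbar\to\cW$ be a morphism to a projective orbifold, and let $\cV$ be an algebraic vector bundle on $\Mbar$. Then
\[
f_!\bigl(\cV\cdot s^*\Th_E\bigr)=\bigl(\rder f_*(\cV\otimes\cO^\vir_{\Mbar})\bigr)^\tp\quad\text{in }K^0_\tp(\cW).
\]
\end{theorem}

For $\cW=\Mbar_{g,n}\times X^n$ this is the first part of Theorem \ref{thm:intro,K}. When $\cW$ is a point, it says that the index of $\cV$ on the symplectic chart is $\chi(\Mbar,\cV\otimes\cO^\vir)$. This covers the descendant invariants of \cite{Lee04}.

\begin{corollary}\label{cor:invariance}
Let $(X,\omega)$ and $(X',\omega')$ be smooth projective varieties with K\"ahler forms.
\begin{enumerate}
\item The class $I_{g,n}(\beta)$ of $(X,\omega)$ is a difference of algebraic vector bundles on $\Mbar_{g,n}\times X^n$.
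\item Let $\varphi:X\to X'$ be a diffeomorphism such that $\omega$ and $\varphi^*\omega'$ are joined by a path of symplectic forms. Then $\varphi$ identifies the classes $(\rder f_*\cO^\vir)^\tp$ of $(X,\beta)$ and of $(X',\varphi_*\beta)$, for all $g$, $n$ and $\beta$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first statement is immediate from Theorem \ref{thm:K}. The classes $I_{g,n}(\beta)$ do not depend on the tame almost complex structure or on the auxiliary data \cite{AMS24}. Since tameness is an open condition on the symplectic form, they are constant along a path of such forms. Theorem \ref{thm:K} then gives the second statement.
\end{proof}

The proof of the theorem uses three lemmas on classical stacks.

\begin{lemma}\label{lem:ambient}
There is a closed embedding $i:\Mbar\to\cP$ in a projective orbifold such that $\cE$ extends to a vector bundle on $\cP$ and $f$ extends to a morphism $\bar f:\cP\to\cW$.
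\end{lemma}

\begin{proof}
The stack $\Mbar$ is a quotient stack with projective coarse space. By \cite[Theorem 5.3]{Kre09} it embeds in a projective orbifold $\cP_0$. The map $\Mbar\to\cP_0\times\cW$ is representable and finite. The direct image of $\cO_{\Mbar}$ is a quotient of a vector bundle, so $\Mbar$ embeds in a projective bundle $\cP_1$ over $\cP_0\times\cW$. In turn, $\cE$ is a quotient of the restriction of a vector bundle on $\cP_1$. We take for $\cP$ the corresponding Grassmann bundle.
\end{proof}

\begin{lemma}\label{lem:RR}
Let $\bar f:\cP\to\cW$ be a morphism of projective orbifolds. For $\cF\in G_0(\cP)$ we have $\bar f_!(\cF^\tp)=(\rder\bar f_*\cF)^\tp$.
\end{lemma}

\begin{proof}
Factor $\bar f$ as its graph $\cP\to\cP\times\cW$ followed by the projection. The graph is representable and finite. Writing $\cP\times\cW$ as a quotient by a general linear group, we can apply Theorem \ref{thm:BFM} to it.

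For the projection, let $\cV$ be a vector bundle on $\cP\times\cW$. Let $\cH$ be the pull-back of a very ample line bundle on the coarse space of $\cP$. The Koszul complex of a generating set of sections of $\cH$ expresses $\cV$ as an integer combination of the bundles $\cV\otimes\cH^{\otimes j}$ with $j\geq1$. If $\cH$ is ample enough, these have no higher cohomology on the fibres over $\cW$. For such a bundle, the index of the Dolbeault family is its bundle of kernels, which is the algebraic direct image.
\end{proof}

Let $M\subset A'$ be any equivariant closed embedding of the classical scheme $M$ in a smooth quasi-projective variety. Let $\mu:A'\to\fh$ be a continuous extension of $\log H$. For $\cF\in G_0(\Mbar)=G_0^\GG(M)$, the class $\alpha_{A'}(\cF)\cdot\mu^*\Th_\fh$ is supported on $M_U$. It does not depend on $\mu$, since the extensions form a convex set. We put
\[
J_{A'}(\cF)=f_!\bigl(\alpha_{A'}(\cF)\cdot\mu^*\Th_\fh\bigr)\in K^0_\tp(\cW).
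\]

\begin{lemma}\label{lem:J}
We have $J_{A'}(\cF)=(\rder f_*\cF)^\tp$.
\end{lemma}

\begin{proof}
Let $M\subset A''$ be a second embedding. Apply Theorem \ref{thm:BFM} and the projection formula to the two projections of $A'\times A''$. We obtain
\[
J_{A'}(\cF)=J_{A'\times A''}(\cF)=J_{A''}(\cF).
\]
So we are free to choose the embedding.

Take $\cP$ as in Lemma \ref{lem:ambient}. Let $\cP^\circ\subset\cP$ be the open substack on which the stabilizers act faithfully on $\cE$. It contains $\Mbar$, because $M$ is a scheme. The frame bundle $A'$ of $\cE$ over $\cP^\circ$ is a smooth algebraic space which is affine over the coarse space of $\cP^\circ$ (see \cite[\S4]{Kre09}). Hence it is a quasi-projective variety, and it contains $M$ as a closed subscheme.

Extend the Hermitian metric of $\cE$ to $\cP^\circ$, and let $\mu$ be the logarithm of the Gram matrix. Deforming the metric changes $\alpha_{A'}(\cF)\cdot\mu^*\Th_\fh$ by a compactly supported homotopy, so we may assume that the metric is smooth. Polar decomposition gives $A'=A'_U\times\fh$, where $\mu$ is the second projection and $[A'_U/G]=\cP^\circ$. Therefore $\alpha_{A'}(\cF)\cdot\mu^*\Th_\fh$ is the Gysin image of the restriction of $\alpha_{A'}(\cF)$ to $A'_U$. The stable complex structure induced on $\cP^\circ$ is $T_{A'}-\mathfrak{gl}_m$, which is its complex tangent bundle.

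The restriction of $\alpha_{A'}(\cF)$ to $A'_U$ is the difference class of a locally free resolution of $i_*\cF$. Its extension by zero to $\cP$ is $(i_*\cF)^\tp$. By Lemma \ref{lem:RR},
\[
J_{A'}(\cF)=\bar f_!\bigl((i_*\cF)^\tp\bigr)=(\rder f_*\cF)^\tp.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:K}]
By Theorem \ref{thm:charts} we may compute the left-hand side with $\cK^\alg$. By Proposition \ref{prop:independence} we may use the embedding $\bbR M\subset A'=P\times\bbA^1$, which has the form \eqref{eq:line}. The map $\bbR M\to\bbR\Mbar$ is flat, so $\cO^\vir_M$ is the pull-back of $\cO^\vir_{\Mbar}$. We obtain
\begin{align*}
f_!\bigl(\cV\cdot s^*\Th_E\bigr)
&=f_!\bigl(\cV\cdot\eu(\bbR M)\cdot\mu^*\Th_\fh\bigr)\\
&=J_{A'}\bigl(\cV\otimes\cO^\vir_{\Mbar}\bigr)&&\text{by Proposition \ref{prop:Ovir} and \eqref{eq:module}}\\
&=\bigl(\rder f_*(\cV\otimes\cO^\vir_{\Mbar})\bigr)^\tp&&\text{by Lemma \ref{lem:J}.}\qedhere
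\end{align*}
\end{proof}

\end{document}
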